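\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Analyticity of thin free boundaries]{Analyticity of Lipschitz free boundaries in thin and nonlocal one-phase problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Lipschitz free boundaries in the one-phase problem for a symmetric stable operator with positive analytic kernel are real analytic. In the thin one-phase problem, every analytic hypersurface occurs locally as a free boundary.
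\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the analyticity of the free boundary in the \emph{thin one-phase problem} and in its nonlocal generalizations.

In the thin problem the unknown is a continuous function $u\ge0$ on a ball of $\R^{n+1}$, whose zero set lies in $\{x_{n+1}=0\}$, such that
\begin{equation}\label{thin}
\begin{cases}
\Delta u=0 & \text{in } \{u>0\},\\
\lim_{t\to0^+}t^{-1/2}u(z+t\nu,0)=1 & \text{for } z\in\Gamma:=\p_{\R^n}\{u(\cdot,0)>0\}.
\end{cases}
\end{equation}
Here $\nu$ is the unit normal pointing into the positivity set. The trace $u(\cdot,0)$ solves a one-phase problem for $(-\Delta)^{1/2}$. More generally, let $n\ge2$, $0<s<1$, and
$$Lu(x):=\frac12\int_{\R^n}\big(2u(x)-u(x+h)-u(x-h)\big)K(h)\,dh,$$
where $K$ is positive, even, homogeneous of degree $-n-2s$, and smooth away from the origin. We study functions $u$ on $\R^n$, nonnegative in $B_1$, that satisfy
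\begin{equation}\label{fb}
\begin{cases}
Lu=f(x) & \text{in } B_1\cap\{u>0\},\\
u/d^s=G(x,\nu) & \text{on } \Gamma:=B_1\cap\p\{u>0\},
\end{cases}
\end{equation}
with $d$ the distance to $\Gamma$ and $G>0$.

Caffarelli, Roquejoffre and Sire \cite{CRS} introduced this problem for $(-\Delta)^s$. For \eqref{thin}, De Silva and Roquejoffre \cite{DR} proved that flat free boundaries are $C^{1,\alpha}$. De Silva and Savin then showed that flat or Lipschitz free boundaries are $C^{2,\alpha}$ \cite{DS1,DS2}, and that $C^{2,\alpha}$ free boundaries are $C^\infty$ \cite{DS3}. For $(-\Delta)^s$, flatness implies $C^{1,\alpha}$ by \cite{DSS}, and $C^\infty$ by a result of Lyu \cite{Ly}. For general kernels, Ros-Oton and Weidner \cite{RW1} proved that flatness implies $C^{1,\alpha}$. Barrios, Ros-Oton and Weidner \cite{BRW} proved that $C^{2,\alpha}$ implies $C^\infty$, and left the intermediate step to future work. Analyticity is known for the classical one-phase problem \cite{KN} and for the thin and fractional obstacle problems \cite{KPS,KRS}. To our knowledge it was open for \eqref{fb}, even in the case \eqref{thin}.

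\begin{thm}\label{main}
Let $u$ be a viscosity solution of \eqref{fb} with $f,G\in C^\infty$. Assume that near $0\in\Gamma$ the set $\{u>0\}$ is the epigraph of a Lipschitz function. Then $\Gamma$ is $C^\infty$ near $0$. If $K|_{S^{n-1}}$, $f$ and $G$ are real analytic, then $\Gamma$ is real analytic near $0$.
\end{thm}

For the thin problem this improves the main theorem of \cite{DS3}, and the conclusion is the best possible.

\begin{thm}\label{iff}
If $u$ solves \eqref{thin} and $\{u(\cdot,0)>0\}$ is locally a Lipschitz epigraph, then $\Gamma$ is real analytic. Conversely, near each of its points, a real analytic hypersurface of $\R^n$ is the free boundary of a solution of \eqref{thin}.
\end{thm}

Theorem \ref{main} applies also to the energy minimizers of \cite{RW1}. They solve \eqref{fb} with $f=0$ and $G=c\,(\int_{S^{n-1}}|\theta\cdot\nu|^{2s}K(\theta)\,d\theta)^{-1/2}$. Rotating the variable $\theta$ shows that $G$ is analytic when $K$ is. In that case, by \cite[Theorems 1.1, 1.3, 1.4]{RW1}, the free boundary of a minimizer is analytic near every flat point. In particular it is analytic on an open dense subset, and everywhere if $n=2$. For $(-\Delta)^s$ the remaining set has dimension at most $n-3$ by \cite{EKPSS}.

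The proof has two parts. First we show that $\Gamma\in C^{1,\alpha}$. The argument of \cite{DS2} rests on a monotonicity formula, and none is known for general $K$. We prove instead a Harnack inequality for the quotients $u_i/u_n$, using Caffarelli's sup-convolutions over balls of variable radius \cite{C}. Caffarelli's computation uses the rotation invariance of $\Delta$. We replace rotations by homogeneous nonlinear maps that preserve the measure $K\,dh$ up to a factor, and construct these by Moser's method \cite{M}.

Next we go from $C^{1,\alpha}$ to analytic in one step. We apply to $u^{1/s}$ the hodograph transform of \cite{KN}, which is close to the domain variations of \cite{DR}. The resulting nonlocal equation is an analytic equation in a weighted $C^{1,\alpha}$ space. We then show that localized tangential translations of its solution depend analytically on the translation. This device is due to Angenent \cite{A}, and it was used for thin obstacle problems in \cite{KRS}. The linearized problem is the one studied in \cite{RW1,RW2}. We obtain the estimate that we need for it from a Wiener--Hopf factorization, in the spirit of \cite{G}.

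Section 2 contains the notation and the known linear results that we use. In Sections 3 and 4 we state the main estimates and deduce Theorem \ref{main}. These estimates are proved in Sections 5, 6 and 7. An implicit function lemma and the converse in Theorem \ref{iff} are left to the Appendix.

\section{Notation and definitions}

\subsection{Notation}
We write $x=(x',x_n)$, $\R^n_+=\{x_n>0\}$, $B_r^+=B_r\cap\R^n_+$, $B_r'=B_r\cap\{x_n=0\}$, and $u_\tau=\tau\cdot\nabla u$. We set
$$U(x):=(x_n)_+^s,\qquad \omega(x):=(1+|x|)^{-n-2s},\qquad L^1_\omega:=L^1(\R^n,\omega\,dx).$$
A pointwise inequality $Lv(x)\le C$ means that the positive part of the integrand defining $Lv(x)$ is integrable and that the integral, possibly $-\infty$, is at most $C$. Lower bounds are read in the same way.

\begin{defn}\label{visc}
A function $u\in C(B_1)\cap L^1_\omega$, nonnegative in $B_1$, is a \emph{viscosity solution} of \eqref{fb} if $Lu=f$ in $B_1\cap\{u>0\}$ and the following holds. Let $z\in\Gamma$, $b>0$, and let $\phi$ be smooth with $\phi(z)=0$, $|\nabla\phi(z)|=1$. If $u\ge b\phi_+^s$ near $z$, then $b\le G(z,\nabla\phi(z))$. If $u\le b\phi_+^s$ near $z$, then $b\ge G(z,\nabla\phi(z))$.
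\end{defn}

The condition on $\Gamma$ in \eqref{thin} is understood in this sense for $u(\cdot,0)$. When $\Gamma\in C^1$, it follows at once from the pointwise condition.

If $\vartheta$ is a cutoff function equal to $1$ near $0$, then near $0$
\begin{equation}\label{trunc}
L(\vartheta u)=Lu+\int(1-\vartheta(z))u(z)K(\cdot-z)\,dz.
\end{equation}
The last term is smooth near $0$, and analytic if $K$ is. So we are free to truncate $u$.

\subsection{Linear estimates}
We use four known facts. For the first two see \cite{FR}.

\smallskip
(A) If $\ell$ is affine, then $L\ell_+^s=0$ in $\{\ell>0\}$. This is a one-dimensional identity integrated over directions. It therefore holds for every even homogeneous kernel that is bounded on $S^{n-1}$, even a complex one.

\smallskip
(B) If $\gamma>0$ and $\gamma,2s+\gamma\notin\mathbb N$, then
$$\|v\|_{C^{2s+\gamma}(B_{1/2})}\le C\big(\|Lv\|_{C^\gamma(B_1)}+\|v\|_{L^\infty(B_1)}+\|v\|_{L^1_\omega}\big).$$
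If $v\ge0$ in $\R^n$, then $\sup_{B_{1/2}}v\le C(\inf_{B_{1/2}}v+\|Lv\|_{L^\infty(B_1)})$.

\smallskip
(C) \cite[Proposition 2.6, Lemma 2.8]{RS}. Let $O$ be a ball or an annulus. Let $d_O$ be smooth and positive in $O$, equal to $\dist(\cdot,O^c)$ near $\p O$, and zero outside $O$. Then $Ld_O^s$ is bounded in $O$. There is also a continuous function $\psi_O$, comparable to $d_O^s$, with $L\psi_O\ge1$ at the points of $O$ close to $\p O$.

\smallskip
(D) \cite[Proposition 3.2]{RS}. Let $0<\alpha<s$, and let $O$ be a $C^{1,\alpha}$ epigraph of norm at most $1$ with $0\in\p O$. Let $v$ be continuous, with $|v|\le1$, $v=0$ in $B_1\setminus O$, and $|Lv|\le\dist(\cdot,\p O)^{\alpha-s}$ in $B_1\cap O$. Then $|v-Q\tilde d^s|\le C|x|^{s+\alpha}$ in $B_{1/2}$ for some $|Q|\le C$. Here $\tilde d\in C^{1,\alpha}(\overline O)$ is a regularized distance, extended by zero. For $O=\R^n_+$ we take $\tilde d=(x_n)_+$.

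\subsection{The spaces $X$ and $Y$}
Given $0<\alpha<\min(s,1-s)$, we fix $\beta$ and $\gamma$ with
$$\max(1+\alpha,2s)<\beta<\min(2,1+2s),\qquad \gamma:=\beta-2s\in(0,1).$$
For scalar or vector functions on $\R^n$ or on $\overline{\R^n_+}$, let $\|\phi\|_X:=\|\phi\|_{C^1}+[\phi]_X$, where
$$[\phi]_X:=[\nabla\phi]_{C^\alpha}+\sup_{y_n>0}y_n^{\beta-1-\alpha}[\nabla\phi]_{C^{\beta-1}(B_{y_n/2}(y))}.$$
On the half-space, $|D^2\phi|\le y_n^{\alpha-1}$ implies $[\phi]_X\le C$. Functions on $\overline{\R^n_+}$ are always extended to $\R^n$ by $\phi(y',-t)=3\phi(y',t)-2\phi(y',2t)$, which is bounded for this norm. We denote by $X_\rho$ the Banach space of real functions on $\overline{\R^n_+}$ that have finite norm and vanish outside $B_\rho$.

For $S\subset\R^n_+$ let
$$\|F\|_{Y(S)}:=\sup_{y\in S}y_n^{s-\alpha}|F(y)|+\sup_{y,z\in S,\ |y-z|\le y_n/2}y_n^{s-\alpha+\gamma}\frac{|F(y)-F(z)|}{|y-z|^\gamma}.$$

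\section{Solutions with Lipschitz free boundary}

Let $u$ be as in Theorem \ref{main}. We extend the free boundary from a neighborhood of $0$ to an entire Lipschitz graph $\{x_n=g(x')\}$, still called $\Gamma$. Set $\Omega=\{x_n>g(x')\}$ and $d=\dist(\cdot,\Gamma)$. After a truncation, $u$ is nonnegative, continuous, compactly supported, and zero outside $\Omega$. The next three results are proved in Section 5.

\begin{prop}\label{growth}
After a further truncation, there are $M\ge1$ and $r_0\in(0,1)$ such that $u$ solves \eqref{fb} near $\overline{B_{r_0}}$ and
\begin{equation}\label{bounds}
u\le Md^s,\quad|\nabla u|\le Md^{s-1}\quad\text{in }\Omega,\qquad u_n\ge M^{-1}d^{s-1}\quad\text{in }\Omega\cap B_{r_0}.
\end{equation}
\end{prop}

In particular $u\ge cd^s$ in $\Omega$ near $0$. The first two bounds give
\begin{equation}\label{diff}
|u(x+h)-u(x)|\le C\min\big(|h|^s,\,|h|\,d(x)^{s-1}\big)\qquad\text{for all }x,h\in\R^n.
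\end{equation}
We also note that $\int_{B_R}d^{s-1}\le CR^{n+s-1}$.

\begin{lem}\label{balls}
Suppose that a ball contained in $\Omega$ (respectively in $\Omega^c$) touches $\Gamma$ at $z\in B_{r_0}$. Let $\nu$ be its inner (respectively outer) normal at $z$. Then
$$u(z+h)=a\,(h\cdot\nu)_+^s+o(|h|^s),$$
with $a\le G(z,\nu)$ (respectively $a\ge G(z,\nu)$).
\end{lem}

We call $r^{-s}u(z+r\,\cdot)$ an \emph{admissible rescaling} if $z\in\Gamma$ and $B_{6r}(z)\subset B_{r_0}$. We keep the names $u,\Omega,f,G$ for the rescaled objects. They satisfy \eqref{bounds} with $B_6$ in place of $B_{r_0}$, and
\begin{equation}\label{data}
|f|\le C,\qquad |\nabla f|+|\nabla_xG|\le Cr\qquad\text{in }B_6.
\end{equation}
Constants may depend on the original solution, but not on $z$ or $r$.

\begin{thm}[Harnack inequality]\label{harnack}
There is $C_0$ with the following property. Let $u$ be an admissible rescaling, and let $\tau\in\R^n$ satisfy $r|\tau|\le1$ and
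$$u_\tau\ge0\ \text{ in }B_5\cap\Omega,\qquad\int_{\R^n}(u_\tau)^-\omega\le1,\qquad\int_{B_4}u_\tau\ge C_0.$$
Then $u_\tau\ge u_n$ in $B_1\cap\Omega$.
\end{thm}

Set $H(x,p):=|p|\,G(x,p/|p|)^{-1/s}$.

\begin{thm}\label{c1a}
For some $0<\alpha<\min(s,1-s)$, the following hold near $0$: $\Gamma\in C^{1,\alpha}$, $u^{1/s}\in C^{1,\alpha}(\overline\Omega)$, and
$$|D^2u^{1/s}|\le Cd^{\alpha-1}\ \text{ in }\Omega,\qquad H(x,\nabla u^{1/s})=1\ \text{ on }\Gamma.$$
\end{thm}

\begin{proof}
Fix $i<n$ and $z\in\Gamma\cap B_{r_0/2}$, and let $R_k=\rho^kr_0/2$. We claim that, for suitable $\rho\le1/6$ and $\alpha\le 1$, there are nested intervals $[a_k,b_k]$ of length $2M^2\rho^{k\alpha}$ such that
$$a_k\le u_i/u_n\le b_k\qquad\text{in }\Omega\cap B_{R_k}(z).$$
We start from $[-M^2,M^2]$ and treat the tails as in \cite{S}.

Assume the claim up to $k$, and rescale with $r=R_{k+1}$. Since $\int_{B_4}u_n\ge c$, one of $u_i-a_ku_n$ and $b_ku_n-u_i$ has integral at least $c(b_k-a_k)/2$ over $B_4$. Say it is the first; the other case is symmetric. Put
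$$\tau=C_1\frac{e_i-a_ke_n}{b_k-a_k},$$
with a fixed $C_1\ge2$ so large that $\int_{B_4}u_\tau\ge C_0$. Then $|\tau|\le C\rho^{-k\alpha}$, so $r|\tau|\le C\rho$. We have $u_\tau\ge0$ in $B_{1/\rho}$ and $(u_\tau)^-\le C|x|^\alpha d^{s-1}$ outside. Indeed, for $\rho^{-j}\le|x|<\rho^{-j-1}$ with $1\le j\le k$ this follows from the claim for $k-j$, and for larger $|x|$ from the bound on $\tau$. Hence $\int(u_\tau)^-\omega\le C\rho^s$.

Fix $\rho$ small, independently of $\alpha$. Theorem \ref{harnack} gives $u_i/u_n\ge a_k+(b_k-a_k)/C_1$ in $B_1\cap\Omega$. The claim follows if $\rho^\alpha\ge1-1/C_1$.

Thus $u$ is nondecreasing in $B_{R_k}(z)$ in the directions $e_i-a_ke_n$ and $b_ke_n-e_i$. So $-b_k\le\p_ig\le-a_k$ within distance $cR_k$ of $z'$, and $g\in C^{1,\alpha}$ near $0$.

By (D), after decreasing $\alpha$, for $z\in\Gamma$ near $0$ and all $x$ we have
$$\big|u(x)-Q_z((x-z)\cdot\nu_z)_+^s\big|\le C|x-z|^{s+\alpha},\qquad c\le Q_z\le C.$$
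Given $x\in\Omega$, let $z$ be a nearest point of $\Gamma$, and apply (B) to this difference in $B_{d(x)}(x)$. Its derivatives of order $j\le2$ at $x$ are $O(d^{s+\alpha-j})$. Therefore $|D^2u^{1/s}|\le Cd^{\alpha-1}$. It follows that $u^{1/s}\in C^{1,\alpha}(\overline\Omega)$, with gradient $Q_z^{1/s}\nu_z$ at $z$.

By Lemma \ref{balls}, $Q_z\le G(z,\nu_z)$ at points with an interior tangent ball, and $Q_z\ge G(z,\nu_z)$ at points with an exterior one. Both sets are dense in $\Gamma$, so equality holds everywhere.
\end{proof}

\section{The one-phase problem in hodograph variables}

\subsection{The transformed operator}
If $\phi:\R^n\to\R^n$ has small $X$ norm, then $\Phi=\mathrm{id}+\phi$ is a diffeomorphism of $\R^n$. We set
$$\mathcal N(\phi):=\big(L(U\circ\Phi^{-1})\big)\circ\Phi\qquad\text{in }B_1^+.$$

\begin{prop}\label{map}
The map $\mathcal N$ is $C^\infty$ from a neighborhood of $0$ in $X$ to $Y(B_1^+)$, and it is analytic if $K$ is. For compactly supported scalar $\zeta\in X$,
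$$D\mathcal N(0)[\zeta e_n]=-L(U_n\zeta).$$
\end{prop}

\subsection{Constant coefficients}
The linearized problem satisfies a Schauder estimate.

\begin{thm}\label{lin}
Let $b\in\R^n$ with $b_n=1$. There are $\rho\in(0,1/8]$ and $C$ such that
$$\|\zeta\|_X\le C\big(\|L(U_n\zeta)\|_{Y(B_1^+)}+\|b\cdot\nabla\zeta\|_{C^\alpha(B_1')}\big)\qquad\text{for all }\zeta\in X_\rho.$$
\end{thm}

No solvability result is needed, thanks to the next lemma.

\begin{lem}\label{ift}
Let $E_1,E_2$ be Banach spaces and $\mathcal L:E_1\to E_2$ a bounded linear map with $\|\mathcal L\zeta\|\ge2c\|\zeta\|$, $c>0$. Let $\mathcal F$ be a $C^\infty$ (analytic) map from $\{|a|<\delta\}\times\{\|\zeta\|<\delta\}\subset\R^{n-1}\times E_1$ to $E_2$, with $\|D_\zeta\mathcal F-\mathcal L\|\le c$. Suppose that $\|\zeta_a\|<\delta$ and $\mathcal F(a,\zeta_a)=0$ for all $|a|<\delta$. Then $a\mapsto\zeta_a$ is $C^\infty$ (analytic).
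\end{lem}

\subsection{Proof of Theorem \ref{main}}
We start from Theorem \ref{c1a}. After a rotation, which keeps $K$ in the same class, and multiplication by a constant, we have $\nabla u^{1/s}(0)=e_n$. Then $b:=\nabla_pH(0,e_n)$ satisfies $b_n=H(0,e_n)=1$ by homogeneity. Take $\rho$ from Theorem \ref{lin}, and fix $\chi\in C_c^\infty(B_\rho)$ with $\chi(0)=1$.

Let $u^r=r^{-s}u(r\,\cdot)$ with $r$ small. Consider the map $x\mapsto(x',u^r(x)^{1/s})$ on the closure of the positivity set. It has an inverse $y\mapsto y+\varphi(y)e_n$ on $\overline{B_4^+}$, and
\begin{equation}\label{hod}
|\varphi|+|\nabla\varphi|\le Cr^\alpha,\qquad|D^2\varphi|\le Cr^\alpha y_n^{\alpha-1}.
\end{equation}
Multiply $\varphi$ by a cutoff function supported in $B_4$ and equal to $1$ on $B_3$. Then \eqref{hod} holds in all of $\R^n_+$. Let $\Phi=\mathrm{id}+\varphi e_n$ and $\tilde u=U\circ\Phi^{-1}$. We have $\tilde u=u^r$ in $B_2$, so in $B_2\cap\{\tilde u>0\}$
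$$L\tilde u=\tilde f,\qquad\tilde f(x):=r^sf(rx)+\int_{B_2^c}(u^r-\tilde u)(z)K(x-z)\,dz.$$
The function $\tilde f$ is smooth (analytic) in $B_2$. Both $u^r$ and $\tilde u$ tend to $U$ in $L^1_\omega$ as $r\to0$, so $\|\tilde f\|_{C^2(B_{3/2})}\to0$.

For small $a\in\R^{n-1}\times\{0\}$ and small $\zeta\in X_\rho$, put
$$\phi_{a,\zeta}=\chi a+(\varphi+\zeta)e_n,\qquad\Phi_{a,\zeta}=\mathrm{id}+\phi_{a,\zeta},$$
$$\mathcal F(a,\zeta)=\Big(\mathcal N(\phi_{a,\zeta})-\tilde f\circ\Phi_{a,\zeta},\ \ H\big(r\Phi_{a,\zeta},(D\Phi_{a,\zeta})^{-T}e_n\big)-1\Big).$$
We view $\mathcal F$ as a map into $Y(B_1^+)\times C^\alpha(B_1')$. Composition with a smooth (analytic) function is a smooth (analytic) operation on $C^1$ and on $C^\alpha$, and $C^1(\overline{B_1^+})$ embeds in $Y(B_1^+)$. With Proposition \ref{map}, this shows that $\mathcal F$ is smooth (analytic). Moreover, as $|a|+\|\zeta\|_X+r\to0$, the derivative $D_\zeta\mathcal F(a,\zeta)$ converges in operator norm to
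$$\mathcal L\xi=-\big(L(U_n\xi),\,b\cdot\nabla\xi\big).$$
By Theorem \ref{lin}, $\mathcal F$ satisfies the hypotheses of Lemma \ref{ift} for some fixed $\delta$ and all small $r$. We also take $\delta$ so small that $y\mapsto y+\chi(y)a$ is a diffeomorphism for $|a|<\delta$.

Now define, for $y_n\ge0$,
$$\zeta_a(y):=\varphi(y+\chi(y)a)-\varphi(y).$$
By \eqref{hod}, $\zeta_a\in X_\rho$ and $\|\zeta_a\|_X\le Cr^\alpha<\delta$ for $r$ small. On $\overline{\R^n_+}$ we have $\Phi_{a,\zeta_a}(y)=\Phi(y+\chi(y)a)$, and the inner map preserves $y_n$. Hence $U\circ\Phi_{a,\zeta_a}^{-1}=\tilde u$ for every $a$. The equation and the free boundary condition for $\tilde u$ now give $\mathcal F(a,\zeta_a)=0$.

By Lemma \ref{ift}, the function $a\mapsto\zeta_a(0)=\varphi(a)$ is smooth (analytic). Its graph is the free boundary of $u^r$ near $0$. \qed

\subsection{The thin problem}
We deduce the first half of Theorem \ref{iff}. Let $0\in\Gamma$, and replace $u$ by its even part in $x_{n+1}$. Let $v$ be a truncation of $u(\cdot,0)$, and let $V$ be the Poisson extension of $v$ to $\{x_{n+1}>0\}$. Near $0$, the harmonic function $u-V$ vanishes on $\{x_{n+1}=0\}$, so it extends analytically by reflection. On $\{v>0\}$ we have $\p_{n+1}u=0$, and so
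$$(-\Delta)^{1/2}v=-\p_{n+1}V=\p_{n+1}(u-V).$$
The right side is analytic in a full neighborhood of $0$, and Theorem \ref{main} applies to $v$.

\section{Proof of the Harnack inequality}

\subsection{Behavior near the free boundary}
The following lemma is a variant of an argument used in \cite{CRoS}.

\begin{lem}\label{gain}
Given $M\ge1$ there is $c_0>0$ with the following property. Let $v,w\in C(\R^n)\cap L^1_\omega$, with $0\le v\le M(1+|x|)^s$ in $\R^n$ and $w\ge0$ in $B_4$. Set $\sigma=\int_{B_4}w$. If $\int w^-\omega\le c_0\sigma$ and
$$Lv\le M,\qquad Lw\ge-c_0\sigma\qquad\text{in }B_3\cap\{v>0\},$$
then $w\ge c_0\sigma v$ in $B_2$.
\end{lem}

\begin{proof}
We may assume $\sigma=1$. Let $0\le\vartheta\le1$ be smooth, zero in $B_2$ and one outside $B_3$. Put $W=w-c_0(v-5M\vartheta)$. If the conclusion fails, $W$ has a negative minimum over $\overline{B_4}$ at a point $x_0$, which must lie in $B_3\cap\{v>0\}$. Then
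$$Cc_0\ge-LW(x_0)=\int(W(z)-W(x_0))K(z-x_0)\,dz\ge c\int_{B_4}W-C\int W^-\omega.$$
The right side is at least $c-Cc_0$. This is false for $c_0$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{growth}]
For $x\in\Omega$ near $0$, let $u^x(y)=d(x)^{-s}u(x+d(x)y)$. This function is positive in $B_1$ and has a free boundary point on $\p B_1$. If $\sigma=\int_{B_4}u^x$ is large, then (C) and Lemma \ref{gain} give $u^x\ge c_0\sigma d_{B_1}^s$. By Definition \ref{visc}, $\sigma\le C$. The Harnack inequality in (B) gives $u^x(0)\le C$. So $u\le Cd^s$ near $0$, and hence $u^x\le C(1+|y|)^s$. Now (B) gives $|\nabla u|\le Cd^{s-1}$ near $0$. After a truncation both bounds are global, and \eqref{diff} holds.

Suppose the lower bound fails. Then there are $x_k\to0$ such that $v^k:=u^{x_k}$ converges, locally uniformly and in $L^1_\omega$, to a function $v$ with $v_n(0)\le0$. The rescaled domains converge to a Lipschitz epigraph $\Omega_\infty$. We have $Lv=0$ in $\Omega_\infty$ and $v=0$ outside, and $v$ satisfies \eqref{diff}.

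First, $v\not\equiv0$. Slide a unit ball upward along the $y_n$-axis until it touches the free boundary of $v^k$. Its center $p_k$ stays bounded. Let $O=B_2(p_k)\setminus\overline{B_1(p_k)}$, and let $\vartheta$ be a cutoff function supported in $B_{3/2}(p_k)$ and equal to $1$ on $B_{5/4}(p_k)$. If $v\equiv0$, then $\vartheta v^k=o(1)$. By \eqref{trunc}, also $L(\vartheta v^k)\le o(1)$ in $\{v^k>0\}\cap B_{9/8}(p_k)$. The maximum principle gives $\vartheta v^k\le o(1)\psi_O$. This contradicts Definition \ref{visc} at the touching point.

Second, $v_n\ge0$. For $t>0$, the function $w=v-v(\cdot+te_n)$ is bounded and uniformly continuous. It satisfies $w\le0$ outside $\Omega_\infty$ and $Lw=0$ in $\Omega_\infty$, and it tends to $0$ far from $\p\Omega_\infty$. If $\sup w>0$, the distance from a maximizing sequence to $\p\Omega_\infty$ stays between two positive constants. A limit of translates of $w$ is then nonconstant and $L$-harmonic near a point of global maximum, which is impossible.

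Finally, $v_n\in L^1_\omega$, $v_n\ge0$, $v_n(0)=0$ and $Lv_n(0)=0$. These force $v_n\equiv0$, hence $v\equiv0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{balls}]
Translate $z$ to $0$. In the first case let $O$ be the ball. In the second let $O$ be an annulus with the ball as its hole. Take any $r_k\to0$ along which $u^k=r_k^{-s}u(r_k\cdot)$ converges to some $u^\infty$. Let $v^k=r_k^{-s}d_O^s(r_k\cdot)$, so that $v^k\to(x\cdot\nu)_+^s$. By \eqref{diff}, it suffices to show that $u^\infty=a(x\cdot\nu)_+^s$ in $B_4$, with $a$ as stated and independent of the sequence.

In the first case let $a$ be the supremum of the $b\ge0$ such that $u\ge b\,d_O^s$ near $0$. Then $a\le G(z,\nu)$. There are $b_k\to a$ with $w^k:=u^k-b_kv^k\ge0$ in $B_4$. The $w^k$ converge in $L^1_\omega$ to $u^\infty-a(x\cdot\nu)_+^s$, which is nonnegative in $\R^n$. By (C), $Lw^k\to0$ uniformly in $B_3\cap\{v^k>0\}$. If the limit of $w^k$ is not zero in $B_4$, Lemma \ref{gain} gives $u^k\ge(b_k+c)v^k$ in $B_2$ for large $k$, with $c>0$ fixed. This contradicts the choice of $a$.

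In the second case let $a$ be the infimum of the $b$ such that $u\le b\,d_O^s$ near $0$. Then $G(z,\nu)\le a\le M$. We argue in the same way with $w^k=b_kv^k-u^k$, and with $u^k$ in the role of $v$ in Lemma \ref{gain}. This would give $(1+c)u^k\le b_kv^k$ in $B_2$, again a contradiction.
\end{proof}

\subsection{Sup-convolutions}
We now construct the maps that take the place of rotations.

\begin{lem}\label{transport}
Let $|e|=1$ and let $p\in\R^n$ be small. There are a number $\kappa=1+O(|p|)$ and an odd measurable map $T$, defined a.e.\ on $\R^n$, which pushes $K\,dh$ forward to $\kappa K\,dh$ and satisfies
$$e\cdot T(h)=(e+p)\cdot h,\qquad|T(h)-h|\le C|p||h|.$$
\end{lem}

\begin{proof}
Choose coordinates with $e=e_n$. The linear map $Sh=h+(p\cdot h)e$ pushes $K$ forward to a smooth, even, homogeneous kernel $K_0$ with $|K_0-K|\le C|p|K$. Choose $\kappa$ so that $k_0=K_0(\cdot,1)$ and $k_1=\kappa K(\cdot,1)$ have the same integral over $\R^{n-1}$. Both are comparable to $(1+|z|)^{-n-2s}$, and $m=k_0-k_1$ satisfies $|m|\le C|p|(1+|z|)^{-n-2s}$.

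There is a smooth vector field $J$ on $\R^{n-1}$ with
$$\dv J=m,\qquad|J|\le C|p|(1+|z|)^{1-n-2s}.$$
Indeed, $J_1(z)=-z\int_1^\infty m(tz)t^{n-2}dt$ has divergence $m$ for $z\ne0$, and it obeys this bound away from $0$. Let $\vartheta$ be a cutoff function equal to $1$ near $0$. Then $m-\dv((1-\vartheta)J_1)$ is smooth, of size $O(|p|)$, supported in a fixed cube, and of mean zero. So it is the divergence of a smooth compactly supported field of size $O(|p|)$, which we add to $(1-\vartheta)J_1$.

Let $k_t=(1-t)k_0+tk_1$ and $V_t=J/k_t$. Then $\p_tk_t+\dv(k_tV_t)=0$ and $|V_t|\le C|p|(1+|z|)$. Hence the time-one map $T'$ of $V_t$ is globally defined, pushes $k_0$ to $k_1$, and satisfies $|T'(z)-z|\le C|p|(1+|z|)$. By evenness and homogeneity, the odd map $T''(h)=(h_nT'(h'/h_n),h_n)$ pushes $K_0$ to $\kappa K$. We take $T=T''\circ S$.
\end{proof}

\begin{lem}\label{sup}
Let $[u]_{C^s(\R^n)}\le A$, $\varphi\ge1$ and $\|\varphi\|_{C^2(\R^n)}\le A$. Define
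$$v(x)=\max\{u(y):|y-x|\le\eps\varphi(x)\}.$$
Suppose that $v(x_0)=u(y_0)$, where $y_0=x_0+\eps\varphi(x_0)e$ and $|e|=1$. Suppose also that $u$ is $C^2$ near $y_0$ and $|Lu(y_0)|\le A$. Then
$$Lv(x_0)\le Lu(y_0)+C\eps\qquad\text{for }\eps\le\eps_0,$$
where $C$ and $\eps_0$ depend only on $A$ and $K$.
\end{lem}

\begin{proof}
Take $T$ from Lemma \ref{transport} with $p=\eps\nabla\varphi(x_0)$, and let $Q(k)=k-\Lambda\eps|k|^2e$. The vector $y_0+Q(Th)-(x_0+h)$ has component
$$\eps\big(\varphi(x_0)+\nabla\varphi(x_0)\cdot h-\Lambda|Th|^2\big)$$
along $e$. Its component orthogonal to $e$ has length at most $C\eps|h|$. As long as the first is at least $\eps/2$, the length of the vector exceeds it by at most $C^2\eps|h|^2$. Fix $\Lambda$ large and then $\rho_0$ small. The length is then at most $\eps\varphi(x_0+h)$ for $|h|\le\rho_0$, so
$$v(x_0+h)\ge u(y_0+Q(Th))\qquad\text{for a.e. }|h|\le\rho_0.$$
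Also $v\ge u$ everywhere. Let $w(k)=u(y_0+k)-u(y_0)$, so that $|w|\le A|k|^s$. Let $\chi$ be a radial cutoff function supported in $B_{\rho_0}$ and equal to $1$ on $B_{\rho_0/2}$. Then
$$-Lv(x_0)\ge\pv\int w(Q(Th))\chi K\,dh+\int w(h+x_0-y_0)(1-\chi)K\,dh.$$
Since $T$ is odd, the even part of $w(Q(Th))$ is $O(|h|^2)$. So the first integral converges absolutely after symmetrization.

In the second integral we move the translation onto the kernel, and obtain $\int w(1-\chi)K+O(\eps)$. In the first we replace $\chi(h)$ by $\chi(Th)$. This costs $O(\eps)$, since the difference is $O(\eps)$ and is supported in a fixed annulus. By Lemma \ref{transport}, the result is $\kappa\,\pv\int w(Q(k))\chi(k)K(k)\,dk$.

Finally, $Q$ pushes $\chi K$ to $\chi K+O(\eps|k|^{1-n-2s})$, with support in $B_1$. This change of variables does not affect the principal value: $Q(B_t)\triangle B_t$ has measure $O(t^{n+1})$, and $wK=O(t^{1-n-2s})$ there. Since $|k|^{s+1-n-2s}$ is integrable in $B_1$, we conclude that
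$$-Lv(x_0)\ge-Lu(y_0)+(\kappa-1)\,\pv\int w\chi K-C\eps.$$
The last integral is bounded by $|Lu(y_0)|+C$, and $\kappa-1=O(\eps)$.
\end{proof}

\subsection{Proof of Theorem \ref{harnack}}
Here $C$ and $c$ do not depend on $\tau$, $C_0$, $t$ or $\eps$. We take $\eps$ small, depending on $u$ and $\tau$ but not on $t$.

Let $\tau'=\tau+M^2e_n$, so that $u_{\tau'}\ge|\nabla u|$ in $B_5\cap\Omega$. Fix $\psi\in C_c^\infty(B_2)$ with $\psi\ge0$ and $\psi=1$ on $B_1$. For $t\in[0,1]$, let $v_t$ be the sup-convolution in Lemma \ref{sup} with $\varphi_t=1+tM^2\psi$. Set
$$w_t=u(\cdot+\eps\tau')-v_t,\qquad I=\{t\in[0,1]:w_t\ge0\text{ in }B_4\}.$$
The set $I$ is closed. It contains $0$, because $u_{\tau'-e}\ge0$ in $B_5$ for all $|e|\le1$. We show below that $I$ is open. Then $1\in I$, and letting $\eps\to0$ gives $u_{\tau'}\ge(1+M^2)|\nabla u|$ in $B_1\cap\Omega$. This implies the theorem.

Let $t\in I$. By \eqref{diff}, $0\le v_t-u\le C\eps d^{s-1}$, and $(u(\cdot+\eps\tau')-u)/\eps\to u_{\tau'}$ in $L^1_\omega$. Hence $\|w_t/\eps-u_\tau\|_{L^1_\omega}\le C$, and
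$$\int_{B_4}w_t\ge(C_0-C)\eps,\qquad\int w_t^-\omega\le C\eps.$$
Let $x\in B_3$ with $v_t(x)>0$. Then $x+\eps\tau'\in\Omega$. Since $u_n>0$, the maximum defining $v_t(x)$ is attained on the boundary of the ball. Lemma \ref{sup}, \eqref{data} and $r|\tau'|\le C$ give $Lv_t(x)\le C$ and $Lw_t(x)\ge-C\eps$. If $C_0$ is large, Lemma \ref{gain} yields
\begin{equation}\label{strict}
u(\cdot+\eps\tau')\ge(1+cC_0\eps)\,v_t\qquad\text{in }B_2.
\end{equation}

We claim that $w_t>0$ on
$$Z_t=\{x\in\operatorname{supp}\psi:\dist(x,\Omega)\le\eps\varphi_t(x)\}.$$
Suppose that $w_t(x_0)=0$ at some $x_0\in Z_t$. By \eqref{strict}, $v_t(x_0)=0$, and so $u(z_0)=0$ at $z_0=x_0+\eps\tau'$. The ball $B_{\eps\varphi_t(x_0)}(x_0)$ lies in $\Omega^c$ and touches $\Gamma$ at a point $y_0=x_0+\eps\varphi_t(x_0)e$. Put $p=\eps\nabla\varphi_t(x_0)$. By Lemma \ref{balls},
$$v_t(x_0+h)\ge u\big(x_0+h+\eps\varphi_t(x_0+h)e\big)\ge G(y_0,e)\big((e+p)\cdot h\big)_+^s+o(|h|^s).$$
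Near $x_0$, the function $v_t$ is positive in $\{x:|x-y_0|<\eps\varphi_t(x)\}$. This set is smooth at its boundary point $x_0$, with inner normal $\nu=(e+p)/|e+p|$. By \eqref{strict}, $z_0$ is therefore a point of $\Gamma$ with an interior tangent ball of normal $\nu$. Lemma \ref{balls} at $z_0$ and \eqref{strict} give
$$G(z_0,\nu)\ge(1+cC_0\eps)\,|e+p|^s\,G(y_0,e).$$
But $|p|\le C\eps$, and $|G(z_0,\nu)-G(y_0,e)|\le C\eps$ by \eqref{data}. For $C_0$ large this is a contradiction, and the claim is proved.

If $I$ were not a neighborhood of $t$ in $[0,1]$, there would be $t_k\to t$ and $x_k\in B_4$ with $w_{t_k}(x_k)<0$. Then $x_k\in\operatorname{supp}\psi$, since $w_{t_k}=w_0$ elsewhere, and $v_{t_k}(x_k)>0$. So $x_k\in Z_{t_k}$. A limit point of $x_k$ lies in $Z_t$ and has $w_t\le0$, contrary to the claim. \qed

\section{Proof of Proposition \ref{map}}

One estimate controls $\mathcal N$ and all of its derivatives. Let $\Psi(h,p,P)$ be a smooth complex function of $h\in\R^n\setminus\{0\}$, $p\in\R^m$ and $P\in\R^{m\times n}$. Assume that it is even and homogeneous of degree $-n-2s$ in the pair $(h,p)$. Let $\|\Psi\|$ be its $C^2$ norm on $\{1\le|h|\le2,\ |p|\le|h|,\ |P|\le1\}$.

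\begin{lem}\label{kernel}
If $\phi:\R^n\to\R^m$ and $\|\phi\|_X\le1$, then
$$N(y):=\pv\int\big(U(y)-U(z)\big)\Psi\big(z-y,\phi(z)-\phi(y),\nabla\phi(z)\big)\,dz$$
satisfies $\|N\|_{Y(B_1^+)}\le C\|\Psi\|$.
\end{lem}

\begin{proof}
Assume $\|\Psi\|=1$. To estimate $N$ near a point of height $r\le1$, replace $\phi$ by $\phi(r\,\cdot)/r$. This replaces $N$ by $r^sN(r\,\cdot)$, and now $|\nabla\phi|\le1$ and $[\phi]_X\le\mu:=r^\alpha$. It suffices to show that
$$|N(y^0)|\le C\mu,\qquad|N(y^0)-N(y^1)|\le C\mu\lambda^\gamma$$
whenever $y^0_n=1$ and $\lambda:=|y^1-y^0|\le1/16$.

Let $k(y,z)$ be the kernel in $N$. Let $k_x(h)=\Psi(h,\nabla\phi(x)h,\nabla\phi(x))$ be the kernel frozen at $x$, which is even and homogeneous. By (A), we may replace $k$ in $N$ by
$$e(y,z)=k(y,z)-k_{y^0}(z-y).$$
Write $t=|z-y^0|$ and $\varpi(t)=\mu\min(t^{\beta-1},t^\alpha)$. Then $|\nabla\phi-\nabla\phi(y^0)|\le C\varpi(t)$ in $B_t(y^0)$. Hence, for $|y-y^0|\le\min(t/2,1/16)$,
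$$|e|+t|\nabla_ye|\le C\varpi(t)t^{-n-2s},\qquad|U(y)-U(z)|\le C\min(t,t^s).$$
Since $\gamma>0$ and $\alpha<s$, this gives $|N(y^0)|\le C\mu$. Since $\gamma<1$, it also shows that the region $t\ge2\lambda$ contributes to $N(y^0)-N(y^1)$ at most
$$C\lambda\int_{2\lambda}^\infty\varpi(t)t^{-1-2s}dt\le C\mu\lambda^\gamma.$$

In the region $t<2\lambda$ we treat $y=y^0$ and $y=y^1$ separately. Write $h=z-y$ and $e=(k-k_y)+(k_y-k_{y^0})$. The first term is $O(\mu|h|^{\beta-1-n-2s})$, and it contributes $C\mu\lambda^\gamma$. The second is even in $h$ and is $O(\mu\lambda^{\beta-1}|h|^{-n-2s})$. By symmetry it contributes $C\mu\lambda^{\beta+1-2s}$ on $B_\lambda(y)$. It contributes $C\mu\lambda^{\beta-2s}$ on the rest of $B_{2\lambda}(y^0)$.
\end{proof}

Changing variables, we find that $\mathcal N(\phi)$ is the function $N$ associated with
$$\Psi(h,p,P)=K(h+p)\det(I+P),$$
which we cut off where $|p|/|h|$ is not small. The principal values agree. Indeed, $\Phi(B_t(y))$ differs from an ellipsoid centered at $\Phi(y)$ by a set of measure $O(t^{n+\beta-1})$, on which the integrand is $O(t^{1-n-2s})$.

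Differentiate the kernel with respect to $\phi$ in the directions $\psi_1,\dots,\psi_j$. The result is a kernel of the same type for the vector function $(\phi,\psi_1,\dots,\psi_j)$. By Lemma \ref{kernel}, it defines a bounded $j$-linear map $\mathcal N_j(\phi)$ with values in $Y(B_1^+)$. The Taylor remainder in one more direction is again of this type. So, for $\phi$ and $\psi$ small,
$$\|\mathcal N_j(\phi+\psi)-\mathcal N_j(\phi)-\mathcal N_{j+1}(\phi)[\,\cdot\,,\psi]\|\le C_j\|\psi\|_X^2.$$
Thus $\mathcal N\in C^\infty$.

If $K$ is analytic, then $K(h+p)$ extends holomorphically to $p\in\mathbb C^n$ with $|p|<c|h|$, and it stays even and homogeneous. The same argument extends $\mathcal N$ to small complex $\phi$, as a $C^1$ map with complex linear differential. This extension is holomorphic.

Finally, let $u^t=U\circ(\mathrm{id}+t\zeta e_n)^{-1}$. The quotients $(u^t-U)/t$ are supported in a fixed ball and bounded by $C|y_n|^{s-1}$. So they converge to $-U_n\zeta$ in $L^1$, and $Lu^t/t\to-L(U_n\zeta)$ in distributions on $B_1^+$. On the other hand, $\mathcal N(0)=0$, so
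$$Lu^t/t=t^{-1}\mathcal N(t\zeta e_n)\circ(\mathrm{id}+t\zeta e_n)^{-1}\to D\mathcal N(0)[\zeta e_n]$$
locally uniformly in $B_1^+$. \qed

\section{Proof of Theorem \ref{lin}}

\subsection{Factorization of the symbol}
The symbol of $L$ is
$$A(\xi)=c\int_{S^{n-1}}|\xi\cdot\theta|^{2s}K(\theta)\,d\theta.$$
It is even and homogeneous of degree $2s$. It is positive and smooth away from $0$, because $K$ is. We normalize $A(e_n)=1$ and write $\xi=(\eta,\tau)$ with $\eta\in\R^{n-1}\setminus\{0\}$. Let
$$q(\eta,\tau)=\log\frac{A(\eta,\tau)}{(1+\tau^2)^s}.$$
For $\tau\ne0$ we have $q=\log A(\eta/\tau,1)-s\log(1+\tau^{-2})$. So $q$ is a smooth function of $\eta$ and of the point $(1-i\tau)/(1+i\tau)$ of the unit circle, and it vanishes at $\tau=\infty$. Splitting its Fourier series, we write $q=2\re q_+$. Here $q_+$ is holomorphic in $\{\im\tau<0\}$, is smooth in $\eta$ and on the corresponding closed disk, and vanishes at $\infty$. Thus
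$$q_+=\frac{\mu(\eta)}{1+i\tau}+O(|\tau|^{-2})\qquad\text{in }\{\im\tau\le0\}.$$
For real $\tau$ set
$$A_+=(1+i\tau)^se^{q_+},\qquad A_-=\overline{A_+},\qquad\lambda(\eta)=s+\mu(\eta).$$
Then $A=A_+A_-$. The functions $A_+$ and $1/A_-$ are symbols in $\tau$ of orders $s$ and $-s$, depending smoothly on $\eta$. By the Paley--Wiener theorem, $A_+(\eta,D_t)$ preserves support in $\{t\ge0\}$, and the kernel $k(\eta,t)$ of $A_-(\eta,D_t)^{-1}$ is supported in $\{t\le0\}$. The symbol bounds give, locally uniformly in $\eta\neq0$,
\begin{equation}\label{kb}
|D_\eta^jk(\eta,t)|\le C_j|t|^{s-1}(1+|t|)^{-2}.
\end{equation}

The next lemma says that the problem is elliptic for every oblique direction $b$.

\begin{lem}\label{ell}
$\re\lambda(\eta)>0$ for all $\eta\ne0$.
\end{lem}

\begin{proof}
By Cauchy's theorem, $\int_\R(q_+-\mu/(1+i\tau))\,d\tau=0$. Hence $\int_{-T}^Tq\,d\tau\to2\pi\re\mu$. Since $\int_\R\log(1+\tau^{-2})\,d\tau=2\pi$, we get
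$$2\pi\re\lambda=\lim_{T\to\infty}\int_{-T}^T\big(\log A(\eta,\tau)-2s\log|\tau|\big)\,d\tau.$$
Write $A(\eta,\tau)=\int|\tau+\sigma|^{2s}dm$, where $\sigma(\theta)=\eta\cdot\theta'/\theta_n$ and $dm=c|\theta_n|^{2s}K\,d\theta$ is a probability measure. By the strict Jensen inequality,
$$J(\tau):=\log A(\eta,\tau)-2s\int\log|\tau+\sigma|\,dm>0.$$
Also $\int_{-T}^T\log|\tau+\sigma|\,d\tau\ge\int_{-T}^T\log|\tau|\,d\tau$ for every real $\sigma$. Therefore $2\pi\re\lambda\ge\int_{-1}^1J>0$.
\end{proof}

\subsection{The estimate on the boundary}

\begin{lem}\label{trace}
Let $\zeta\in X$ have compact support. Put $F=L(U_n\zeta)$ and $h=b\cdot\nabla\zeta(\cdot,0)$. If $|F|\le y_n^{\alpha-s}$ in $\R^n_+$ and $[h]_{C^\alpha}\le1$, then $[\nabla\zeta(\cdot,0)]_{C^\alpha}\le C$, with $C$ independent of the support.
\end{lem}

\begin{proof}
A hat denotes the Fourier transform in $y'$, and $t=y_n$. Fix $\eta\ne0$. Let $z_0=\hat\zeta(\eta,0)$, $z_1=\p_t\hat\zeta(\eta,0)$, and $w(t)=s\,t_+^{s-1}\hat\zeta(\eta,t)$. Since $\zeta\in C^{1,\alpha}$ and $s+\alpha<1$,
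$$w=s\,e^{-t}\big(z_0t_+^{s-1}+(z_0+z_1)t_+^s\big)+R,$$
where $R\in C^{s+\alpha}(\R)$ decays exponentially. With $c_s=\int_0^\infty t^se^{-t}dt$, the Fourier transform of $w-R$ in $t$ is
$$c_s(1+i\tau)^{-s}\Big(z_0+\frac{s(z_0+z_1)}{1+i\tau}\Big).$$
Its product with $A_+$ is $c_s\big(z_0+(\lambda z_0+sz_1)/(1+i\tau)\big)$ plus an integrable function. Also $A_+(\eta,D_t)R\in C^\alpha(\R)$. Therefore
$$Z:=A_+(\eta,D_t)w=c_sz_0\delta_0+c_s(\lambda z_0+sz_1)e^{-t}\mathbf 1_{\{t>0\}}+Z_1,$$
with $Z_1$ continuous. Since $Z$ is supported in $\{t\ge0\}$, we have $Z_1(0)=0$.

On the other hand, $Z=k*(A(\eta,D_t)w)$, and $A(\eta,D_t)w=\hat F(\eta,\cdot)$ for $t>0$. So for $t>0$
$$Z(t)=\int_0^\infty k(\eta,-t')\hat F(\eta,t+t')\,dt'.$$
Since $F=O(|y|^{-n-2s})$ at infinity, $\|F(\cdot,t)\|_{L^1}\le C_\zeta t^{\alpha-s}$. By \eqref{kb} and dominated convergence we may let $t\to0^+$. Using $z_1=\hat h-i(b'\cdot\eta)z_0$, we obtain
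$$\big(\lambda(\eta)-is\,b'\cdot\eta\big)\hat\zeta(\eta,0)=c_s^{-1}\int_0^\infty k(\eta,-t)\hat F(\eta,t)\,dt-s\,\hat h(\eta).$$

By Lemma \ref{ell}, the factor $m(\eta)$ on the left is smooth and nonzero for $\eta\ne0$. Let $\psi\in C_c^\infty(\R^{n-1}\setminus\{0\})$ generate a dyadic partition of unity. The inverse Fourier transform of $\psi/m$ is a Schwartz function of mean zero. By \eqref{kb}, that of $\psi\,k(\cdot,-t)/m$ has $L^1$ norm at most $Ct^{s-1}(1+t)^{-2}$. Hence
$$\|\psi(D')\zeta(\cdot,0)\|_{L^\infty}\le C\int_0^\infty t^{\alpha-1}(1+t)^{-2}dt+C[h]_{C^\alpha}\le C.$$
The hypotheses are invariant under $\zeta\mapsto r^{-1-\alpha}\zeta(r\,\cdot)$. So
$$\|\psi(2^{-j}D')\zeta(\cdot,0)\|_{L^\infty}\le C2^{-j(1+\alpha)}\qquad\text{for all }j\in\mathbb Z.$$
This bounds the $C^\alpha$ seminorm of the tangential derivatives. The normal derivative equals $h-b'\cdot\nabla'\zeta$.
\end{proof}

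\subsection{The estimate in the half-space}
If $\xi\in X_\rho$ with $\rho\le1/4$, then $\|U_n\xi\|_{L^1}\le C\rho\|\xi\|_X$. Outside $B_{1/2}$, the function $L(U_n\xi)$ is the integral of $U_n\xi$ against a smooth kernel. Thus
\begin{equation}\label{far}
\|L(U_n\xi)\|_{Y(\R^n_+)}\le\|L(U_n\xi)\|_{Y(B_1^+)}+C\rho\|\xi\|_X.
\end{equation}
By Proposition \ref{map}, the right side is at most $C\|\xi\|_X$. Since the last term in \eqref{far} can be absorbed for $\rho$ small, it suffices to prove that $\|\zeta\|_X\le C$ whenever
$$\zeta\in X_{1/8},\qquad\|L(U_n\zeta)\|_{Y(\R^n_+)}+\|b\cdot\nabla\zeta\|_{C^\alpha(B_1')}\le1.$$

By Lemma \ref{trace}, $\zeta_0=\zeta(\cdot,0)$ is bounded in $C^{1,\alpha}$ and $\zeta_1=\p_n\zeta(\cdot,0)$ is bounded in $C^\alpha$. Let $\varrho_t$ be an even mollifier on $\R^{n-1}$ at scale $t$. Let $\vartheta\in C_c^\infty(B_{1/4})$ be equal to $1$ on $B_{1/6}$, and set
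$$\bar\zeta=\vartheta\cdot\big(\varrho_{y_n}*\zeta_0+y_n\,\varrho_{y_n}*\zeta_1\big).$$
This function agrees with $\zeta$ to first order on $\{y_n=0\}$, and $|D^2\bar\zeta|\le Cy_n^{\alpha-1}$. So $\|\bar\zeta\|_X\le C$.

The function $w=U_n(\zeta-\bar\zeta)$ is continuous and compactly supported. It is $O(y_n^{s+\alpha})$, with a constant that we do not yet control, and $\|Lw\|_{Y(\R^n_+)}\le C$. For $z\in\{y_n=0\}$ and $R$ large, apply (D) to $R^{-s-\alpha}w(z+R\,\cdot)$. The coefficient $Q$ must vanish. Letting $R\to\infty$, we get $|w(y)|\le C|y-z|^{s+\alpha}$. Hence $|w|\le Cy_n^{s+\alpha}$.

Now apply (B) to $w$ in balls of radius comparable to $y_n$, and divide by $U_n$. We obtain
$$|\nabla(\zeta-\bar\zeta)|\le Cy_n^\alpha,\qquad[\nabla(\zeta-\bar\zeta)]_{C^{\beta-1}(B_{y_n/2}(y))}\le Cy_n^{1+\alpha-\beta}.$$
Since $\beta-1>\alpha$, these bounds give $\|\zeta-\bar\zeta\|_X\le C$. \qed

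\section{Appendix}

\begin{proof}[Proof of Lemma \ref{ift}]
We have $\|\mathcal F(a,\zeta)-\mathcal F(a,\zeta')\|\ge c\|\zeta-\zeta'\|$. So, for fixed $a$,
$$c\|\zeta_{a+h}-\zeta_a\|\le\|\mathcal F(a+h,\zeta_a)\|=O(|h|).$$
Let $T_a=D_\zeta\mathcal F(a,\zeta_a)$, so that $\|T_a\xi\|\ge c\|\xi\|$. Then
$$T_a(\zeta_{a+h}-\zeta_a)=-D_a\mathcal F(a,\zeta_a)h+o(|h|).$$
Hence the difference quotients of $\zeta_a$ are Cauchy, and $T_a\p_i\zeta_a=-\p_{a_i}\mathcal F(a,\zeta_a)$.

In general, if $T_ax_a=y_a$ with $T_a$ and $y_a$ of class $C^k$, then $x_a$ is of class $C^k$. For $k=0$ this follows from the lower bound on $T_a$. For $k\ge1$, difference quotients give $T\p_ix=\p_iy-(\p_iT)x$, and we use induction. Applying this repeatedly to $x_a=\p_i\zeta_a$, we get $\zeta_a\in C^\infty$.

Now let $\mathcal F$ be analytic. Locally uniformly in $a$, its Taylor coefficients $\mathcal F_j$ at $(a,\zeta_a)$, viewed as multilinear maps, have norm at most $R^j$ for some $R$. For a unit vector $e$, let $c_k$ be the $k$-th Taylor coefficient of $t\mapsto(a+te,\zeta_{a+te})$ at $t=0$. Then $\|c_1\|\le C$. For $k\ge2$ we have $c_k\in\{0\}\times E_1$ and
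$$T_ac_k=-\sum_{j\ge2}\ \sum_{k_1+\dots+k_j=k,\ k_i\ge1}\mathcal F_j(c_{k_1},\dots,c_{k_j}).$$
By induction, $\sum_{k\ge1}\|c_k\|t^k$ is majorized by the solution $m(t)$ of
$$m=Ct+c^{-1}\sum_{j\ge2}(Rm)^j,\qquad m(0)=0.$$
This solution is analytic by the scalar implicit function theorem. Thus $\|\p_e^k\zeta_a\|\le C^kk!$, uniformly in $e$ and locally uniformly in $a$. So $\zeta_a$ is analytic.
\end{proof}

\begin{proof}[Proof of the converse in Theorem \ref{iff}]
We look for a solution that branches along a complex characteristic surface, as in Hadamard's classical construction of singular solutions. Let $y\in\R^{n-1}$ be analytic coordinates on $\Gamma$, extended to be constant along the normals. Let $t$ be the signed distance to $\Gamma$ in $\R^n$, and $z=t+ix_{n+1}$. In these coordinates
$$\Delta V=4\p_z\p_{\bar z}V+(\p_z+\p_{\bar z})(\kappa V)+PV,\qquad P=\sum_{|\mu|\le2}c_\mu\p_y^\mu,$$
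where $\kappa$ and the $c_\mu$ are real analytic functions of $y$ and $\sigma=z+\bar z$.

Consider formal series $V=z^{1/2}a(y,z,\bar z)$, where $a$ is a power series with real coefficients. Let $I$ and $\bar I$ denote termwise integration in $z$ and $\bar z$. The equation
$$V=z^{1/2}-\tfrac14\big((I+\bar I)(\kappa V)+I\bar IPV\big)$$
determines $a=1+O(|z|)$ by recursion on the degree in $(z,\bar z)$. It implies $\Delta V=0$.

To prove convergence, let $J=\int_0^\sigma$. If a series $a$ is majorized by $B(y,z+\bar z)$, then $z^{-1/2}I(z^{1/2}a)$ and $\bar Ia$ are majorized by $(JB)(y,z+\bar z)$. This is because
$$\frac1{j+3/2}\binom kj\le\frac1{j+1}\binom kj=\frac1{k+1}\binom{k+1}{j+1}.$$
Let $\kappa^*$ and $P^*$ be obtained by replacing the Taylor coefficients of $\kappa$ and of the $c_\mu$ by their absolute values. By induction on the degree, our series $a$ is majorized by $B(y,z+\bar z)$, where $B=1+J(\kappa^*B)+J^2(P^*B)$. Equivalently,
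$$B_{\sigma\sigma}=(\kappa^*B)_\sigma+P^*B,\qquad B(y,0)=1,\qquad B_\sigma(y,0)=\kappa^*(y,0).$$
By the Cauchy--Kovalevskaya theorem $B$ converges, and hence so does $a$.

Take the principal branch of $z^{1/2}$ and set $u=\re V$. This function is harmonic away from the slit $\{t\le0,\ x_{n+1}=0\}$. Since $\im a=O(|x_{n+1}|)$ and $x_{n+1}=2\re z^{1/2}\im z^{1/2}$, we have
$$u=\re z^{1/2}\,\big(1+O(|z|)\big).$$
So in a small ball $u$ vanishes on the slit, is positive elsewhere, and satisfies \eqref{thin}.
\end{proof}

\end{document}
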